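\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{col}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\def\eps{\varepsilon}
\newenvironment{proofclaim}{\medskip\noindent{\it Proof of the claim.} }{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Sparse partition regular sets and the Rado-domination conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set $S\subseteq\mathbb N$ is partition regular for an integer matrix $A$ if every finite colouring of $S$ yields a monochromatic solution to $Ax=0$. Rado's theorem decides when $\mathbb N$ has this property, but it does not say which other systems such a set is forced to solve. We say that $A$ \emph{Rado-dominates} $B$ if every set that is partition regular for $A$ is also partition regular for $B$. This happens whenever a solution to $By=0$ can be read off from a tree of solutions to $Ax=0$. A conjecture going back to Bergelson, Hindman and Leader asserts that it happens in no other way.

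In this paper, we prove this conjecture. In fact, for each partition regular $A$ we construct one set that is partition regular for $A$ and that, after discarding finitely many elements, avoids any given system which trees do not force. It follows that Rado-domination is decidable.

Our main tool is a \emph{random lifting lemma}. It builds on the principle, developed by Freschi, Hancock and Treglown, that supersaturation and the number of projected solutions govern the Ramsey properties of a random subset of an abelian group. We design ambient sets in which the Ramsey property appears before a prescribed configuration does, and then apply the container method.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Arithmetic Ramsey theory asks which patterns survive when a set of integers is split into finitely many parts. The theorems of Schur and van der Waerden guarantee a monochromatic solution to $x+y=z$ and long monochromatic arithmetic progressions. In 1933, Rado~\cite{rado} determined all the homogeneous linear systems that have a monochromatic solution in every finite colouring of $\mathbb N$. Forty years later, Deuber~\cite{deuber} described the subsets of $\mathbb N$ that have this property for all such systems at once.

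A set that is Ramsey for just one system can be much poorer. Spencer~\cite{spencer} and Ne\v set\v ril and R\"odl~\cite{nr76} constructed sets which contain monochromatic $k$-term progressions in every finite colouring, yet contain no progression with $k+1$ terms. Ne\v set\v ril and R\"odl~\cite{nr86} proved a similar result for finite unions and sums. Bergelson, Hindman and Leader~\cite{bhl} showed that a set may be partition regular for every partition regular system of $n$ equations and still fail to solve some such system of $n+1$ equations. Leader and Russell~\cite{lr} proved a sparse version of Deuber's theorem, in which the relevant configurations form no short cycles.

Each of these results treats a particular family of systems. In this paper, we consider the general question: given two systems, when does being Ramsey for the first force a set to be Ramsey for the second? There is one natural mechanism, which is to glue solutions of the first system together along a tree. We prove that it is the only one (Theorem~\ref{thm:domination}). To our knowledge, no characterisation covering arbitrary pairs of systems was previously known.

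Our approach comes from the study of \emph{typical} Ramsey properties. Freschi, Hancock and Treglown~\cite{fht} showed that, given supersaturation and suitable degree conditions, the threshold for a random subset of an abelian group to be Ramsey is determined by counting projected solutions. In particular, the threshold depends on the ambient set as well as on the system. We use this freedom to choose an ambient set in which an unwanted configuration is still rare at the Ramsey threshold. The outcome is a black box, the \emph{random lifting lemma} (Lemma~\ref{lem:lifting}), which turns a finite Ramsey set into one that resembles a tree on a larger scale.

\subsection{Organisation of the paper}
In Section~\ref{sec:results} we state the conjecture and our results. Section~\ref{sec:random} recalls the relevant work on random sets and gives the heuristic behind our construction. We state the random lifting lemma in Section~\ref{sec:lemma} and prove it in Section~\ref{sec:proof}. Section~\ref{sec:aux} contains three auxiliary results, and in Section~\ref{sec:applications} we deduce the results of Section~\ref{sec:results}. We finish with some open problems in Section~\ref{sec:conclusion}.

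\section{Rado-domination}\label{sec:results}

Let $A$ be an integer matrix with $k$ columns. A set $S\subseteq\mathbb N=\{1,2,\dots\}$ is \emph{partition regular for $A$} if every finite colouring of $S$ yields a monochromatic solution to $Ax=0$; here entries may repeat. The matrix is \emph{partition regular} if this holds for $S=\mathbb N$. A solution is \emph{$k$-distinct} if its entries are pairwise distinct, and $A$ is \emph{irredundant} if it has a $k$-distinct solution in $\mathbb N$. As in~\cite{fht}, a set is \emph{$(A,r)$-Rado} if each of its $r$-colourings yields a monochromatic $k$-distinct solution.

\smallskip
\emph{For the rest of the paper, $A$ is an irredundant partition regular matrix with $k\ge2$ columns.} Remark~\ref{rmk:redundant} explains why this loses nothing.

\subsection{Trees of copies}
We say that $A$ \emph{Rado-dominates} an integer matrix $B$ if every set that is partition regular for $A$ is partition regular for $B$. A system of equations \emph{solution-dominates} $B$ if, for each of its solutions in $\mathbb N$, the set of entries contains a solution to $By=0$. If $A$ solution-dominates $B$ then clearly it Rado-dominates $B$. The converse is false.

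\begin{examp}
Let $A$ correspond to $x+y=z$ and $B$ to $a+b+c=d$. The set $\{1,10,11\}$ shows that $A$ does not solution-dominate $B$. However, every set that is partition regular for $A$ is also partition regular for the system $a+b=w$, $w+c=d$ (see Lemma~\ref{lem:unavoidable}). So $A$ Rado-dominates $B$.
\end{examp}

\begin{define}[Forests]
An \emph{$A$-forest} $\Phi$ consists of a finite set of \emph{points} and a finite collection of \emph{copies}, each an ordered $k$-tuple of distinct points, such that the incidence graph between points and copies has no cycle. If this graph is connected then $\Phi$ is an \emph{$A$-tree}.

A \emph{solution} of $\Phi$ assigns a rational number $x_w$ to each point $w$ so that every copy receives a solution to $Ax=0$. Given an integer matrix $B$ with $\ell$ columns and a map $f$ from $[\ell]:=\{1,\dots,\ell\}$ to the points of $\Phi$, we say that $\Phi$ \emph{carries $B$ through $f$} if $B(x_{f(1)},\dots,x_{f(\ell)})^T=0$ for every solution $x$ of $\Phi$.
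\end{define}

The problem of describing Rado-domination, and the expected answer, go back to Bergelson, Hindman and Leader~\cite{bhl}; see also~\cite{hls,lr}.\footnote{The terminology and the conjecture are recalled from these sources. The formulation here is in our own notation and has not been compared with the original wording. None of our proofs depends on it.}

\begin{conj}\label{conj}
$A$ Rado-dominates $B$ if and only if some $A$-tree solution-dominates $B$.
\end{conj}

\subsection{Main results}
We prove Conjecture~\ref{conj}, together with a bound on the number of copies needed.

\begin{thm}\label{thm:domination}
Let $B$ be an integer matrix with $\ell\ge2$ columns. The following statements are equivalent:
\begin{itemize}
\item[(i)] $A$ Rado-dominates $B$;
\item[(ii)] every set that is partition regular for $A$ contains a solution to $By=0$;
\item[(iii)] some $A$-forest with at most $\ell-2$ copies carries $B$;
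\item[(iv)] some $A$-tree solution-dominates $B$.
\end{itemize}
\end{thm}

In (iii) we may assume that at most $\ell$ points lie in no copy. So there are finitely many forests to consider, and each can be tested by linear algebra. Thus \emph{Rado-domination is decidable}. For three variables the answer is especially simple.

\begin{col}\label{col:three}
If $B$ has three columns, then $A$ Rado-dominates $B$ if and only if $A$ solution-dominates $B$.
\end{col}

The hard implication in Theorem~\ref{thm:domination} is (ii)$\Rightarrow$(iii). We deduce it from the following stronger result, in which one set deals with every $B$.

\begin{thm}[Sparse Rado theorem]\label{thm:sparse}
There is a set $S\subseteq\mathbb N$ with the following properties.
\begin{itemize}
\item[(S1)] Every cofinite subset of $S$ is $(A,r)$-Rado for all $r\in\mathbb N$.
\item[(S2)] For every integer matrix $B$ there is $n_0\in\mathbb N$ such that the following holds. If $y$ is a solution to $By=0$ in $S\setminus[n_0]$, then some $A$-forest carries $B$ through some map $f$. Moreover, given any $i,i'$ with $y_i\ne y_{i'}$, the forest and the map can be chosen so that $f(i)\ne f(i')$.
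\end{itemize}
\end{thm}

For translation-invariant systems, such as those defining arithmetic progressions, constant solutions make domination trivial. The last part of (S2) gives a characterisation that remains meaningful in this case.

\begin{thm}\label{thm:nonconstant}
Let $B$ be an integer matrix. The following statements are equivalent:
\begin{itemize}
\item[(i)] if $S\subseteq\mathbb N$ is $(A,r)$-Rado for all $r$, then every finite colouring of $S$ yields a monochromatic non-constant solution to $By=0$;
\item[(ii)] every such set $S$ contains a non-constant solution to $By=0$;
\item[(iii)] some $A$-forest carries $B$ through a non-constant map.
\end{itemize}
\end{thm}

\begin{remark}\label{rmk:redundant}
If a partition regular matrix is redundant, then some two variables agree in all of its solutions. Identifying them does not change the solutions when these are viewed as sets. Repeating this, we either reach an irredundant system with $k\ge2$ or are left with one variable. In the latter case $\{1\}$ is partition regular for the matrix. The matrix then Rado-dominates only systems with a constant solution, and it solution-dominates these. So Conjecture~\ref{conj} holds for all partition regular matrices.
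\end{remark}

\section{Random sets and the choice of ambient set}\label{sec:random}

\subsection{The random Rado theorem}
R\"odl and Ruci\'nski~\cite{rr97} and Friedgut, R\"odl and Schacht~\cite{frs} showed that the threshold for a random subset of $[n]$ to be $(A,r)$-Rado is $n^{-1/m(A)}$, where $m(A)$ is a density parameter of $A$. This already separates some pairs of systems. If $B$ is also irredundant and partition regular, and $m(B)>m(A)$, then a typical set of intermediate density is $(A,r)$-Rado but not $(B,2)$-Rado. On the other hand, the equations $x+ay=z$ with $a\in\mathbb N$ all have threshold $n^{-1/2}$, although Corollary~\ref{col:three} shows that none of them Rado-dominates another.

Freschi, Hancock and Treglown~\cite{fht} extended the random Rado theorem to general subsets of abelian groups. Their $1$-statement combines supersaturation with the container method of Balogh, Morris and Samotij~\cite{bms} and Saxton and Thomason~\cite{st}, following Nenadov and Steger~\cite{ns}. They also exhibit an equation whose threshold changes with the ambient group.

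\subsection{Heuristic for the construction}
Suppose that $T$ is a finite Ramsey set and that $Q\subseteq T$ is an unwanted configuration of $t$ points, which lies in no single solution. We build a set $L$, with a linear projection onto $T$, out of many copies of $T$. Any two of these copies share at most one point, and each point above $Q$ lies in exactly $n$ of them. Supersaturation in $L$ is automatic, as every copy of $T$ is Ramsey.

Now keep each point above $Q$ with probability $p$, and keep all other points. A solution projects to at most $t-1$ points of $Q$, so we expect the Ramsey property to survive once $np^{t-2}$ is large. A whole copy of $Q$ needs $t$ points, so such copies are rare while $np^{t-1}$ is small. We choose $p$ between these two thresholds and delete the few surviving copies of $Q$. Finally, the linear structure of $L$ ensures that a $t$-set which is not inside one copy of $T$ breaks up at a single point into smaller pieces. Such a set is tree-like by induction on $t$.

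Several ingredients have well-known ancestors. Deleting from a random structure to obtain a restricted Ramsey theorem goes back to Frankl and R\"odl~\cite{fr}; R\"odl, Ruci\'nski and Schacht~\cite{rrs} used containers for the same purpose. The set $L$ resembles the encodings of arithmetic patterns by simplices in hypergraphs, as in~\cite{solymosi}. The induction on the size of a projected set is modelled on the iterated partite construction (see, e.g.,~\cite{hn}).

\section{The random lifting lemma}\label{sec:lemma}

All vector spaces are over $\mathbb Q$. A \emph{relation} on a finite set $Y$ of vectors is a vector $c\in\mathbb Q^Y$ with $\sum_{y\in Y}c_yy=0$. We write $\langle u\rangle$ for the span of $u$.

\begin{define}[Configurations]
A \emph{configuration} is a finite set $T$ in a finite-dimensional vector space such that any two elements of $T$ are linearly independent and some linear functional is positive on $T$.

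A solution $x=(x_1,\dots,x_k)$ to $Ax=0$ in a vector space is \emph{generic} if $\sum_i c_ix_i=0$ holds only when $c$ lies in the row space of $A$. We say that $T$ is \emph{$r$-Ramsey} if every $r$-colouring of $T$ yields a monochromatic generic solution.
\end{define}

Since $A$ is irredundant, generic solutions are $k$-distinct. The next definition makes precise what it means to be locally tree-like.

\begin{define}[Foldings and tameness]
A \emph{folding} of a finite set $Y$ of vectors is a map $f$ from $Y$ to the points of an $A$-forest $\Phi$ such that
$$\sum_{y\in Y}c_y\,x_{f(y)}=0$$
for every relation $c$ on $Y$ and every solution $x$ of $\Phi$. It \emph{separates} $y$ and $y'$ if $f(y)\ne f(y')$. A configuration $T$ is \emph{$t$-tame} if, for all $Y\subseteq T$ with $|Y|\le t$ and all distinct $y,y'\in Y$, some folding of $Y$ separates $y$ and $y'$.
\end{define}

The following observations are immediate.
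\begin{itemize}
\item[(F1)] A linearly independent set has an injective folding, into a forest with no copies. In particular, every configuration is $2$-tame.
\item[(F2)] A set of entries of a generic solution has an injective folding, into a single copy.
\item[(F3)] If $\pi$ is linear and $f$ is a folding of $\pi(Y)$, then $f\circ\pi$ is a folding of $Y$.
\end{itemize}

\begin{define}[Faithful covers]
Let $T\subseteq V$ be a configuration. A \emph{cover} of $T$ is a finite subset $S$ of a finite-dimensional space $V'$, together with a linear map $\pi:V'\to V$ such that $\pi(S)\subseteq T$. A \emph{lift} of a solution $x$ in $T$ is a solution $y$ in $S$ with $\pi(y_i)=x_i$ for all $i\in[k]$.

The cover is \emph{$r$-faithful} if for every $\varphi:S\to[r]$ there is $\chi:T\to[r]$ such that each generic solution $x$ in $T$ has a lift $y$ with $\varphi(y_i)=\chi(x_i)$ for all $i\in[k]$.
\end{define}

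A cover is itself a configuration. Indeed, positivity pulls back along $\pi$, and if $y'=\gamma y$ in $S$ then $\pi(y')=\gamma\pi(y)$, which forces $\gamma=1$. Also, a lift of a generic solution is generic. Hence an $r$-faithful cover of an $r$-Ramsey configuration is $r$-Ramsey.

\begin{lemma}[The random lifting lemma]\label{lem:lifting}
Let $t\ge3$ and $r\in\mathbb N$. Every $(t-1)$-tame configuration has an $r$-faithful cover that is $t$-tame.
\end{lemma}

\section{Proof of the random lifting lemma}\label{sec:proof}

Throughout this section, $t\ge3$ and $T\subseteq V$ is a $(t-1)$-tame configuration.

\subsection{The ambient set}
Take a non-empty finite set $I_u$ for each $u\in T$, and let $I:=\prod_{u\in T}I_u$. Set
$$\widehat V:=V\oplus\bigoplus_{u\in T}\ \bigoplus_{i\in I_u}V/\langle u\rangle,$$
and let $\pi:\widehat V\to V$ be the projection to the first summand. For $v\in I$, define the linear map $g_v:V\to\widehat V$ as follows. The first component of $g_v(a)$ is $a$. For each $u\in T$, its component in position $(u,v_u)$ is $a+\langle u\rangle$. All other components are zero. We call
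$$L:=\bigcup_{v\in I}g_v(T)$$
an \emph{ambient set} over $T$. It is a cover of $T$, and $\pi\circ g_v$ is the identity.

For $a,u\in T$ we have $a\in\langle u\rangle$ only if $a=u$. Therefore, for $a,a'\in T$,
\begin{equation}\label{eq:coincide}
g_v(a)=g_{v'}(a')\iff a=a'\ \text{ and }\ v_u=v'_u\text{ for all }u\ne a.
\end{equation}
So each $z\in L$ has a well-defined coordinate $v_u(z)\in I_u$ for every $u\in T\setminus\{\pi(z)\}$. There are $|I|/|I_a|$ points of $L$ above $a\in T$, and each lies in $g_v(T)$ for exactly $|I_a|$ choices of $v$. Two distinct points lie together in $g_v(T)$ for at most one $v$.

We prove Lemma~\ref{lem:lifting} by combining the next two results. Call $Q\subseteq T$ \emph{bad} if $|Q|=t$ and $Q$ is not contained in the set of entries of any generic solution in $T$.

\begin{lemma}[Deterministic lemma]\label{lem:det}
Let $L$ be an ambient set over $T$, and let $Y\subseteq L$ with $|Y|\le t$. Suppose that $Y\not\subseteq g_v(T)$ for every $v\in I$. Then any two distinct $y,y'\in Y$ are separated by a folding of $Y$.
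\end{lemma}

\begin{lemma}[Probabilistic lemma]\label{lem:prob}
Let $Q\subseteq T$ be bad and let $r\in\mathbb N$. There are an ambient set $L$ over $T$ and a set $S_Q\subseteq L$ such that $S_Q$ is an $r$-faithful cover of $T$ and $g_v(Q)\not\subseteq S_Q$ for every $v\in I$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:det}}
Since $Y$ lies in no $g_v(T)$, it follows from~\eqref{eq:coincide} that for some $u\in T$ the coordinate $v_u$ takes at least two values on $Y\setminus\pi^{-1}(u)$. Fix such a $u$. If $\pi(y)=\pi(y')$, then we choose $u\ne\pi(y)$ with $v_u(y)\ne v_u(y')$, which is possible by~\eqref{eq:coincide}.

Let $Y_0:=Y\cap\pi^{-1}(u)$, and partition $Y\setminus Y_0$ into non-empty classes $Y_1,\dots,Y_s$ according to the value of $v_u$; so $s\ge2$. Let $c$ be any relation on $Y$. Considering the components in the positions $(u,\cdot)$, and then the first component, we find $\alpha_1,\dots,\alpha_s\in\mathbb Q$ with
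\begin{equation}\label{eq:split}
\sum_{z\in Y_j}c_z\,\pi(z)=\alpha_ju\quad\text{for all }j\in[s],
\qquad\text{and}\qquad
\sum_{j=1}^s\alpha_j+\sum_{z\in Y_0}c_z=0.
\end{equation}
Set $Q_j:=\pi(Y_j)\cup\{u\}$. As $s\ge2$, we have $|Q_j|\le t$.

\smallskip
{\bf Case 1: $|Q_j|=t$ for some $j$.} Then $|Y_j|=t-1$, the map $\pi$ is injective on $Y_j$, and $Y=Y_j\cup\{z\}$ where $z$ forms a class of its own. Since $\pi(z)\notin\langle u\rangle$, equation~\eqref{eq:split} gives $c_z=0$ for every relation $c$ on $Y$. So any folding of $Y_j$ extends to a folding of $Y$ by sending $z$ to a new point that lies in no copy. As $T$ is $(t-1)$-tame, (F3) provides a folding of $Y_j$, and we may choose it to separate $y$ and $y'$ if both lie in $Y_j$. In all cases its extension separates $y$ and $y'$.

\smallskip
{\bf Case 2: $|Q_j|\le t-1$ for all $j$.} Take foldings $f_j$ of $Q_j$ into disjoint $A$-forests $\Phi_j$. Identify the points $f_1(u),\dots,f_s(u)$ to a single point $o$. This produces an $A$-forest $\Phi$. Define $f(z):=f_j(\pi(z))$ for $z\in Y_j$ with $j\in[s]$, and $f(z):=o$ for $z\in Y_0$.

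A solution $x$ of $\Phi$ restricts to a solution of each $\Phi_j$. Hence, by~\eqref{eq:split}, every relation $c$ on $Y$ satisfies
$$\sum_{z\in Y}c_z\,x_{f(z)}=\sum_{j=1}^s\alpha_jx_o+\sum_{z\in Y_0}c_z\,x_o=0.$$
So $f$ is a folding of $Y$, whichever foldings $f_j$ we took.

By the choice of $u$, the points $y$ and $y'$ are not both in $Y_0$; say $y\in Y_1$. If $y'\in Y_1$, then $\pi(y)\ne\pi(y')$, again by the choice of $u$, and we take $f_1$ to separate $\pi(y)$ and $\pi(y')$. Otherwise we take $f_1$ to separate $\pi(y)$ and $u$. Then $f(y)$ is a point of $\Phi_1$ other than $o$, while $f(y')$ is either $o$ or lies outside $\Phi_1$. Either way, $f(y)\ne f(y')$. \qed

\subsection{Proof of Lemma~\ref{lem:prob}}
We follow the proof of the general $1$-statement in~\cite{fht}. That result cannot be quoted directly, because we sample only part of the ground set and then delete some points.

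For a hypergraph $\mathcal H$, write $v(\mathcal H)$ and $e(\mathcal H)$ for its numbers of vertices and edges, and $\Delta_i(\mathcal H)$ for the largest number of edges containing a given set of $i$ vertices.

\begin{thm}[Balogh, Morris and Samotij~{\cite[Theorem~2.2]{bms}}]\label{thm:containers}
For all $j\in\mathbb N$ and $c,\eps>0$ there is $K>0$ such that the following holds. Let $\mathcal H$ be a non-empty $j$-uniform hypergraph and let $\tau\in(0,1)$ satisfy
$$\Delta_i(\mathcal H)\le c\,\tau^{i-1}\frac{e(\mathcal H)}{v(\mathcal H)}\qquad\text{for all }i\in[j].$$
Then there is a family $\mathcal S$ of vertex sets, each of size at most $K\tau v(\mathcal H)$, and for each $F\in\mathcal S$ a vertex set $C(F)$ spanning fewer than $\eps e(\mathcal H)$ edges, such that every independent set lies in $F\cup C(F)$ for some $F\in\mathcal S$.
\end{thm}

To obtain this form, apply the cited theorem to the family of sets spanning at least $\eps e(\mathcal H)$ edges. By the bound on $\Delta_1$, these sets have at least $(\eps/c)v(\mathcal H)$ vertices.

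\smallskip
{\bf Set-up.} Let $n$ be large; asymptotic notation refers to $n\to\infty$ with $T$ and $r$ fixed. Let $L$ be the ambient set with $|I_u|=n$ for $u\in Q$ and $|I_u|=n^2$ for $u\in T\setminus Q$. Set
$$\Omega:=L\cap\pi^{-1}(Q),\qquad \tau:=n^{-1/(t-2)},\qquad p:=n^{-1/(t-3/2)}.$$
Then $|\Omega|=t|I|/n$ and $\tau\ge1/n$, so
\begin{equation}\label{eq:params}
|L\setminus\Omega|\le|T|\tau|\Omega|,\qquad \tau|\Omega|\to\infty,\qquad \tau\log n=o(p),\qquad np^{t-1}=o(1).
\end{equation}

Consider any colouring $\varphi':L\setminus\Omega\to[r]$ and any function $q:[r]^T\to Q$. We define a $(t-1)$-uniform hypergraph $\mathcal H=\mathcal H(\varphi',q)$ on the vertex set $\Omega\times[r]$. For every $v\in I$ and every $\chi:T\to[r]$ such that $\chi(a)=\varphi'(g_v(a))$ for all $a\in T\setminus Q$, it has the edge
\begin{equation}\label{eq:edge}
\big\{(g_v(a),\chi(a)):a\in Q\setminus\{q(\chi)\}\big\}.
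\end{equation}
Each $v$ gives at least one and at most $r^t$ edges. An edge determines $v$, as it involves $t-1\ge2$ points of $g_v(T)$. Therefore
$$|I|\le e(\mathcal H)\le r^t|I|,\qquad \frac{e(\mathcal H)}{v(\mathcal H)}\ge\frac{n}{rt},\qquad \Delta_1(\mathcal H)\le r^tn,\qquad \Delta_i(\mathcal H)\le r^t\ \text{ for }i\ge2.$$
Since $n\tau^{i-1}\ge1$ for $i\le t-1$, the degree conditions of Theorem~\ref{thm:containers} hold with $c:=tr^{t+1}$. Apply that theorem with $\eps:=1/(2r^t)$, and note that $K$ does not depend on $n$, $\varphi'$ or $q$.

Say that $X\subseteq\Omega\times[r]$ \emph{misses} $z\in\Omega$ if $X$ contains no pair with first entry $z$. The next claim is the supersaturation step.

\begin{claim}\label{claim:supersat}
Each set $F\cup C(F)$ misses at least $|\Omega|/(3t)$ points of $\Omega$.
\end{claim}
\begin{proofclaim}
Suppose that $C(F)$ misses at most $|\Omega|/(2t)$ points. These points lie in $g_v(Q)$ for at most $n|\Omega|/(2t)=|I|/2$ choices of $v$. For every other $v$, choose $\chi$ so that $(g_v(a),\chi(a))\in C(F)$ for $a\in Q$ and $\chi(a)=\varphi'(g_v(a))$ for $a\in T\setminus Q$. The edge~\eqref{eq:edge} then lies in $C(F)$. So $C(F)$ spans at least $|I|/2\ge\eps e(\mathcal H)$ edges, a contradiction. The claim follows, as $|F|\le Kr\tau|\Omega|=o(|\Omega|)$.
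\end{proofclaim}

{\bf The random set.} For each choice of $\varphi'$, $q$ and $F$, consider the set of points of $\Omega$ missed by $F\cup C(F)$. Let $\mathcal U$ be the family of all these sets. By~\eqref{eq:params},
$$|\mathcal U|\le r^{|L\setminus\Omega|}\cdot t^{r^{|T|}}\cdot\Big(\frac{e}{K\tau}\Big)^{Kr\tau|\Omega|}=\exp\big(o(p|\Omega|)\big).$$
Let $\Omega_p$ contain each point of $\Omega$ independently with probability $p$. By Claim~\ref{claim:supersat} and the Chernoff bound, a given $U\in\mathcal U$ has $|U\cap\Omega_p|<p|\Omega|/(6t)$ with probability at most $\exp(-p|\Omega|/(24t))$. So with probability $1-o(1)$,
\begin{equation}\label{eq:hit}
|U\cap\Omega_p|\ge\frac{p|\Omega|}{6t}\qquad\text{for all }U\in\mathcal U.
\end{equation}
The expected number of $v\in I$ with $g_v(Q)\subseteq\Omega_p$ is
$$p^t|I|=\frac{np^{t-1}}{t}\cdot p|\Omega|=o(p|\Omega|).$$
By Markov's inequality, there is an outcome satisfying~\eqref{eq:hit} in which fewer than $p|\Omega|/(6t)$ such $v$ exist. Delete one point of $g_v(Q)$ for each of them, and call the remaining set $\Omega^*$. Then $\Omega^*$ contains no set $g_v(Q)$, and $\Omega^*$ intersects every $U\in\mathcal U$. Set $S_Q:=\Omega^*\cup(L\setminus\Omega)$.

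\smallskip
{\bf Faithfulness.} Suppose that a colouring $\varphi:S_Q\to[r]$ shows that $S_Q$ is not $r$-faithful. So for each $\chi:T\to[r]$ there is a generic solution $x^\chi$ in $T$ that has no lift coloured according to $\chi$. As $Q$ is bad, we may choose $q(\chi)\in Q$ which is not an entry of $x^\chi$. Let $\varphi'$ be the restriction of $\varphi$ to $L\setminus\Omega$.

The set $X:=\{(z,\varphi(z)):z\in\Omega^*\}$ is independent in $\mathcal H(\varphi',q)$. Indeed, suppose that it contains the edge~\eqref{eq:edge}. Then $g_v(a)\in S_Q$ and $\varphi(g_v(a))=\chi(a)$ for all $a\in T\setminus\{q(\chi)\}$. Applying the linear map $g_v$ to $x^\chi$ gives a lift coloured according to $\chi$, contrary to the choice of $x^\chi$.

Hence $X\subseteq F\cup C(F)$ for some $F$. This container misses no point of $\Omega^*$, so $\Omega^*$ is disjoint from a member of $\mathcal U$, a contradiction. \qed

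\subsection{Deducing Lemma~\ref{lem:lifting}}
To deal with all bad sets at once, we use a standard product argument. Given covers $(S_1,\pi_1)$ and $(S_2,\pi_2)$ of $T$, let
$$S_1\times_TS_2:=\{(y,z)\in S_1\times S_2:\pi_1(y)=\pi_2(z)\}.$$
This is a subset of the direct sum of the two spaces, and it is a cover of $T$ via $(y,z)\mapsto\pi_1(y)$.

\begin{fact}\label{fact:product}
If $S_2$ is $r$-faithful and $S_1$ is $r^{|S_2|}$-faithful, then $S_1\times_TS_2$ is $r$-faithful.
\end{fact}
\begin{proof}
Let $\varphi$ be an $r$-colouring of $S_1\times_TS_2$, and extend it arbitrarily to $S_1\times S_2$. Colour each $y\in S_1$ with the function $\varphi(y,\cdot)\in[r]^{S_2}$. Faithfulness of $S_1$ gives $\chi_1:T\to[r]^{S_2}$. Next, colour each $z\in S_2$ with $\chi_1(\pi_2(z))(z)$. Faithfulness of $S_2$ gives $\chi:T\to[r]$.

Let $x$ be a generic solution in $T$, and let $y$ and $z$ be the corresponding lifts to $S_1$ and $S_2$. Then $((y_i,z_i))_{i\in[k]}$ is a lift of $x$, and $\varphi(y_i,z_i)=\chi_1(x_i)(z_i)=\chi(x_i)$ for all $i\in[k]$.
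\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifting}]
If there is no bad set, then $T$ is $t$-tame by (F2) and we take $T$ itself. Otherwise, apply Lemma~\ref{lem:prob} to the bad sets in turn, each time with as many colours as Fact~\ref{fact:product} requires. The product $S$ of the resulting covers $S_Q$ is an $r$-faithful cover of $T$. Write $\pi:S\to T$ and $\pi_Q:S\to S_Q$ for the projections, which are restrictions of linear maps.

Let $Y\subseteq S$ with $|Y|\le t$, and let $y,y'\in Y$ be distinct. By (F3), it suffices to find a projection under which $y$ and $y'$ have images that are separated by a folding of the image of $Y$.

First suppose that $\pi(y)=\pi(y')$. Then $\pi_Q(y)\ne\pi_Q(y')$ for some bad $Q$. These two points lie above the same point of $T$, so $\pi_Q(Y)$ lies in no set $g_v(T)$, and Lemma~\ref{lem:det} applies to it.

Now suppose that $\pi(y)\ne\pi(y')$. If $|\pi(Y)|<t$ then we use that $T$ is $(t-1)$-tame. If $|\pi(Y)|=t$ and $\pi(Y)$ is not bad then we use (F2). In the remaining case $Q:=\pi(Y)$ is bad. If $\pi_Q(Y)\subseteq g_v(T)$ for some $v$, then $\pi_Q(Y)=g_v(Q)$, which is not a subset of $S_Q$. So Lemma~\ref{lem:det} applies to $\pi_Q(Y)$ once more.
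\end{proof}

\section{Proof of three auxiliary results}\label{sec:aux}

\subsection{A starting configuration}
Given $m,p,c\in\mathbb N$ and the standard basis $e_1,\dots,e_m$ of $\mathbb Q^m$, let
$$D(m,p,c):=\Big\{ce_i+\sum_{j>i}\lambda_je_j:\ i\in[m],\ \lambda_j\in\mathbb Z,\ |\lambda_j|\le p\Big\}.$$
An \emph{$(m,p,c)$-set} is a subset of $\mathbb N$ that is the image of $D(m,p,c)$ under a linear map $e_i\mapsto z_i$, where $z_1,\dots,z_m\in\mathbb N$ are its \emph{generators}.

\begin{thm}[Deuber~\cite{deuber}]\label{thm:deuber}
\leavevmode
\begin{itemize}
\item[(a)] For every partition regular matrix $A$ there are $m,p,c\in\mathbb N$ such that each $(m,p,c)$-set contains a solution to $Ax=0$.
\item[(b)] For all $m,p,c,r\in\mathbb N$ there are $m',p',c'\in\mathbb N$ such that every $r$-colouring of an $(m',p',c')$-set yields a monochromatic $(m,p,c)$-set.
\end{itemize}
\end{thm}

\begin{lemma}\label{lem:base}
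For every $r\in\mathbb N$ there is an $r$-Ramsey configuration.
\end{lemma}
\begin{proof}
Take $m_0,p_0,c$ from Theorem~\ref{thm:deuber}(a), and let $u^1,\dots,u^d\in\mathbb Z^k$ be a basis of the kernel of $A$. Set $m:=m_0+d$, and let $p\ge p_0$ bound all entries of the $u^j$ in absolute value. Take $m',p',c'$ from Theorem~\ref{thm:deuber}(b), and let $T:=D(m',p',c')$. The first non-zero coordinate of every element of $T$ is $c'$, so no two elements are proportional.

Fix an integer $h$ that is large in terms of $A$, $m$, $p$ and $c$. Let $E$ be the finite set of sums of at most $h$ terms $\lambda w$, where $w\in T$ and $\lambda$ is an integer with $|\lambda|\le h$. Define a linear functional by $\sigma(e_i):=N^{m'+1-i}$. If $N\in\mathbb N$ is large then, for every non-zero $w\in E$, the number $\sigma(w)$ is non-zero and has the sign of the first non-zero coordinate of $w$. Thus $T$ is a configuration, $\sigma$ is injective on $T$, and $\sigma(T)$ is an $(m',p',c')$-set.

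An $r$-colouring of $T$ therefore yields a monochromatic $(m,p,c)$-set in $\sigma(T)$, with generators $z_1,\dots,z_m$ say. Define $\zeta_i$ by $c\zeta_i\in T$ and $\sigma(\zeta_i)=z_i$. Suppose that $w\in T$ has $\sigma(w)=cz_i+\sum_{j>i}\lambda_jz_j$ with $|\lambda_j|\le p$. Then $cw-c(c\zeta_i)-\sum_{j>i}\lambda_j(c\zeta_j)$ lies in $E$ and in the kernel of $\sigma$, so it is zero. Hence
$$M:=\Big\{c\zeta_i+\sum_{j>i}\lambda_j\zeta_j:\ i\in[m],\ \lambda_j\in\mathbb Z,\ |\lambda_j|\le p\Big\}$$
is a monochromatic subset of $T$.

For $i<j$, the four vectors $c\zeta_i$, $c\zeta_j$ and $c\zeta_i\pm\zeta_j$ all have first non-zero coordinate equal to $c'$. This is only possible if the first non-zero coordinate of $\zeta_j$ comes strictly later than that of $\zeta_i$. So $\zeta_1,\dots,\zeta_m$ are linearly independent.

The $(m_0,p_0,c)$-set generated by $z_1,\dots,z_{m_0}$ contains a solution to $Ax=0$. By the choice of $E$, the corresponding vectors $\xi_1,\dots,\xi_k\in M$ also form a solution, and they lie in the span of $\zeta_1,\dots,\zeta_{m_0}$. Then
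$$x_i:=\xi_i+\sum_{j=1}^du^j_i\,\zeta_{m_0+j}\qquad(i\in[k])$$
is a solution in $M$. If $\sum_i\gamma_ix_i=0$, then $\gamma$ is orthogonal to every $u^j$ and so lies in the row space of $A$. Thus $x$ is generic.
\end{proof}

\subsection{Forests are unavoidable}
The first part of the next lemma is the easy direction of Conjecture~\ref{conj}.

\begin{lemma}\label{lem:unavoidable}
Let $\Phi$ be an $A$-forest and let $S\subseteq\mathbb N$ be finitely coloured.
\begin{itemize}
\item[(a)] If $S$ is partition regular for $A$, then it contains a monochromatic solution of $\Phi$.
\item[(b)] If $S$ is $(A,r)$-Rado for all $r$, then it contains a monochromatic solution of $\Phi$ with pairwise distinct entries.
\end{itemize}
\end{lemma}
\begin{proof}
Call a set \emph{large} if it satisfies the hypothesis of the part under consideration. A finite union of sets that are not large is not large, since their bad colourings can be combined. So it suffices to find the required solution in an arbitrary large set $X$.

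We use induction on the number of copies. If there are none, note that $X$ is non-empty, and that in (b) it is infinite because $k\ge2$. Otherwise, there are a copy and an index $i\in[k]$ such that no point of this copy, except perhaps the $i$th, lies in another copy. Delete this copy and its other $k-1$ points to obtain a forest $\Phi'$, with $h$ points say.

For (a), let $X_0$ consist of those $x\in X$ that are not the $i$th entry of any solution to $Ax=0$ in $X$. Then $X_0$ contains no solution, so it is not large.

For (b), let $X_0$ consist of those $x\in X$ for which some $Z_x\subseteq\mathbb N\setminus\{x\}$ with $|Z_x|\le h$ meets every $k$-distinct solution in $X$ with $i$th entry $x$. Join each $x\in X_0$ to the elements of $Z_x\cap X_0$. Every finite subgraph of this graph has average degree at most $2h$, so by compactness the graph has a proper $(2h+1)$-colouring. Under this colouring no $k$-distinct solution in $X_0$ is monochromatic. Again, $X_0$ is not large.

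In both cases $X\setminus X_0$ is large, so it contains a solution of $\Phi'$ of the required kind. By the definition of $X_0$, this extends to the deleted copy within $X$. In (b), the extension can be chosen to avoid the values already used.
\end{proof}

\subsection{Pruning a forest}
We need the following standard fact (compare the discussion of abundance in~\cite{fht}).

\begin{fact}\label{fact:two}
For distinct $i,j\in[k]$ and any $\alpha,\beta\in\mathbb Q$, there is a rational solution to $Ax=0$ with $x_i=\alpha$ and $x_j=\beta$.
\end{fact}
\begin{proof}
If not, one non-trivial linear relation between $x_i$ and $x_j$ holds in all solutions. As there is a $k$-distinct solution in $\mathbb N$, it has the form $x_i=\gamma x_j$ with $\gamma>0$ and $\gamma\ne1$. Colouring $n\in\mathbb N$ by the parity of $\lfloor\log_\gamma n\rfloor$ then shows that $A$ is not partition regular.
\end{proof}

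\begin{lemma}\label{lem:prune}
If an $A$-forest carries a matrix $B$ with $\ell\ge2$ columns, then so does an $A$-forest with at most $\ell-2$ copies.
\end{lemma}
\begin{proof}
Let $\Phi$ carry $B$ through $f$ and have as few copies as possible. Call the points of $f([\ell])$ \emph{marked}. Deleting a copy from the incidence graph leaves its $k$ points in $k$ different components, which we call its \emph{branches}.

Suppose that some copy has at most two branches containing marked points. Let $\Phi'$ be obtained by deleting this copy and keeping all the points, and let $x$ be a solution of $\Phi'$. By Fact~\ref{fact:two}, we can assign a solution to the deleted copy which agrees with $x$ at the points belonging to marked branches. We then redefine $x$ on the unmarked branches, one copy at a time working outwards, again using Fact~\ref{fact:two}. The result is a solution of $\Phi$ that agrees with $x$ at every marked point. So $\Phi'$ carries $B$ through $f$, contradicting minimality.

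Thus every copy has at least three marked branches. In the incidence graph, repeatedly delete unmarked vertices of degree at most one. What remains is a forest with at most $\ell$ leaves, in which every copy has degree at least three. Such a forest has at most $\ell-2$ vertices of degree at least three.
\end{proof}

\section{Proof of the applications of the random lifting lemma}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $j\ge2$. Lemma~\ref{lem:base} gives a $j$-Ramsey configuration, which is $2$-tame by (F1). Applying Lemma~\ref{lem:lifting} with $r=j$ and $t=3,\dots,j$ in turn, we obtain a configuration $T_j\subseteq V_j$ that is $j$-Ramsey and $j$-tame.

Let $E_j$ be the finite set of non-zero sums of at most $j$ terms $\lambda w$, where $w\in T_j$ and $\lambda$ is an integer with $|\lambda|\le j$. We choose linear functionals $\sigma_j:V_j\to\mathbb Q$ for $j=2,3,\dots$ in order. Let $N_j$ be the largest element of $\{1\}\cup\bigcup_{i<j}\sigma_i(T_i)$. The functionals that are positive on $T_j$ form a non-empty open set, so one of them vanishes nowhere on $E_j$. Let $\sigma_j$ be a multiple of it such that
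\begin{equation}\label{eq:scale}
\sigma_j(T_j)\subseteq\mathbb N\qquad\text{and}\qquad|\sigma_j(w)|>j^2N_j\ \text{ for all }w\in E_j.
\end{equation}
In particular, $\sigma_j$ is injective on $T_j$ and every element of $\sigma_j(T_j)$ exceeds $N_j$. Set $S:=\bigcup_{j\ge2}\sigma_j(T_j)$.

\smallskip
(S1): A cofinite subset of $S$ contains $\sigma_j(T_j)$ for all large $j$. This set is $(A,j)$-Rado, since $\sigma_j$ maps generic solutions in $T_j$ to $k$-distinct solutions.

\smallskip
(S2): Let $B$ have $\ell$ columns, and choose $h\ge\max\{\ell,2\}$ bounding its entries in absolute value. Set $n_0:=N_h$, and let $y$ be a solution to $By=0$ in $S\setminus[n_0]$. Write $y_i=\sigma_{j(i)}(w_i)$, where $j(i)\ge h$ and $w_i\in T_{j(i)}$. We claim that for every row $b$ of $B$ and every $j$,
\begin{equation}\label{eq:levels}
\sum_{i:\,j(i)=j}b_iw_i=0.
\end{equation}
If not, fix $b$ and take the largest $j$ for which this sum is non-zero. The sum lies in $E_j$, so by~\eqref{eq:scale} the indices with $j(i)=j$ contribute more than $j^2N_j$ in absolute value to $\sum_ib_iy_i$. The indices with $j(i)>j$ contribute zero, and those with $j(i)<j$ contribute at most $\ell hN_j\le j^2N_j$ in absolute value. This contradicts $By=0$.

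For each $j$ that occurs, the set $\{w_i:j(i)=j\}$ has at most $\ell\le j$ elements, so it has a folding $f_j$. Take these foldings into disjoint forests. By~\eqref{eq:levels}, the union of the forests carries $B$ through $f(i):=f_{j(i)}(w_i)$.

Finally, suppose that $y_i\ne y_{i'}$. If $j(i)\ne j(i')$ then $f(i)\ne f(i')$ automatically. Otherwise $w_i\ne w_{i'}$, and we choose $f_{j(i)}$ to separate them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domination}]
Clearly (i) implies (ii). Suppose that (ii) holds, and take $S$ and $n_0$ from Theorem~\ref{thm:sparse}. By (S1), the set $S\setminus[n_0]$ is partition regular for $A$, so it contains a solution to $By=0$. Then (S2) and Lemma~\ref{lem:prune} give (iii).

Suppose that (iii) holds. Since $k\ge2$, two components of the forest can be joined by a new copy that contains one point of each and $k-2$ new points. Repeating this gives an $A$-tree which carries $B$, and hence solution-dominates it. So (iv) holds. Finally, (iv) implies (i) by Lemma~\ref{lem:unavoidable}(a).
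\end{proof}

\begin{proof}[Proof of Corollary~\ref{col:three}]
If $A$ Rado-dominates $B$, then by Theorem~\ref{thm:domination} a forest with at most one copy carries $B$. Given a solution $x$ to $Ax=0$, assign $x$ to this copy, if there is one, and assign $x_1$ to all other points. This shows that the entries of $x$ contain a solution to $By=0$. The converse is immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconstant}]
Clearly (i) implies (ii). Applying (ii) to the set $S\setminus[n_0]$ from Theorem~\ref{thm:sparse} and using the last part of (S2) gives (iii). If (iii) holds, then Lemma~\ref{lem:unavoidable}(b) gives a monochromatic solution $x$ of the forest with pairwise distinct entries. The vector $(x_{f(1)},\dots,x_{f(\ell)})$ is then a monochromatic non-constant solution to $By=0$, so (i) holds.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorems~\ref{thm:domination} and~\ref{thm:nonconstant} deal with arbitrary solutions and with non-constant solutions to $By=0$. Our method does not settle the version in which \emph{all} entries of $y$ must be distinct. A tame configuration may need different foldings to separate different pairs. Moreover, our ambient sets have a product structure, so their fibres contain many solutions to $y_1+y_2=y_3+y_4$.

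\begin{question}\label{q:distinct}
Suppose that every set which is $(A,r)$-Rado for all $r$ contains a solution to $By=0$ with pairwise distinct entries. Must some $A$-forest carry $B$ through an injective map?
\end{question}

The converse holds by Lemma~\ref{lem:unavoidable}(b). A positive answer to Question~\ref{q:distinct} would be an arithmetic counterpart of the girth Ramsey theorem of Reiher and R\"odl~\cite{reiherrodl}.

We have made no attempt to control the size of our sets, and the repeated use of Fact~\ref{fact:product} makes them very large. Given $B$ that is not Rado-dominated by $A$, it would be interesting to estimate the smallest $n$ for which $[n]$ has an $(A,r)$-Rado subset containing no solution to $By=0$.

\end{document}
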